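\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\w{\wedge}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\area}{area}

\title{Classifying symplectic forms on 4--manifolds\\ which vanish on circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed, connected, oriented 4--manifold, let $a\in H^2(X;\R)$ have positive square, and let $\Sigma$ be a surface on whose components $a$ is positive. We determine the weak homotopy type of the space of near-symplectic forms in the class $a$ which have nonempty zero set and are positive on $\Sigma$: it does not change if the forms are required to be closed only at their zeros. In particular, formally homotopic forms are deformation equivalent, with no births, deaths or mergers of zero circles. Under the necessary conditions along the circles, they become isotopic after a change in an arbitrarily small ball. We also obtain the theorem of Gay and Kirby for every such $a$ and $\Sigma$, with no extra handle and no hypothesis on the complement.
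\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a closed, connected, oriented, smooth 4--manifold. A $2$--form $\phi$ on $X$ is \emph{near-positive} if at each point either $\phi^2>0$, or $\phi=0$ and the image of $\nabla\phi\colon TX\to\Lambda^2$ is a $3$--plane on which the wedge product is positive definite. Equivalently, $\phi$ is a transverse section of $\Lambda^2_+$ for some metric \cite{ADK,Pe}. Its zero set $Z$ is a union of circles. A closed near-positive form is \emph{near-symplectic}. Gay and Kirby \cite{GK} built near-symplectic forms from topological data: a suitable surface, a $\text{spin}^\C$ structure and a list of signs. We show that, once there is a zero circle, topological data govern not only the existence of these forms but also their uniqueness, and families of them of every dimension.

Call a near-positive form \emph{formal} if $d\phi=0$ at the points of $Z$. Every near-positive form can be deformed to a formal one without moving $Z$ (Lemma~\ref{formal}).

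Let $a\in H^2(X;\R)$ satisfy $a^2>0$. Let $\Sigma$ be a closed oriented surface, possibly empty, immersed in $X$ with transverse double points, and suppose that $a\cdot\Sigma_i>0$ for each component $\Sigma_i$. Write $\mathcal F(\Sigma)$ for the space of formal forms which have nonempty zero set and are positive on $\Sigma$, with the $C^\infty$ topology. Write $\mathcal N(a,\Sigma)$ for the subspace of closed forms in the class $a$.

\begin{theorem}\label{main}
The inclusion $\mathcal N(a,\Sigma)\subset\mathcal F(\Sigma)$ is a weak homotopy equivalence. Moreover:
\begin{enumerate}
\item Two forms in $\mathcal N(a,\Sigma)$ which are joined by a path in $\mathcal F(\Sigma)$ with constant zero set are joined by such a path in $\mathcal N(a,\Sigma)$.
\item Every form in $\mathcal F(\Sigma)$ is joined to $\mathcal N(a,\Sigma)$ by a path with constant zero set.
\end{enumerate}
\end{theorem}

\begin{remark}
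None of the hypotheses can be dropped. The inequalities on $a$ follow by integrating $\omega^2$ over $X$ and $\omega$ over $\Sigma_i$. The zero set has to be nonempty, since $\#^3\C P^2$ has nondegenerate $2$--forms but no symplectic form \cite{Ta1}.
\end{remark}

The earlier comparison results allow the zero set to change. Honda \cite{Ho1} joins cohomologous near-symplectic forms by paths along which circles are born, die, split and merge. Perutz \cite{Pe} and Taubes \cite{Ta3}, following Luttinger and Simpson, alter a given form so as to reach any positive number of circles. On the side of existence, broken Lefschetz pencils give near-symplectic forms which are positive on the fibers, with the zero set dictated by the pencil \cite{ADK,Le}. Eliashberg and Murphy \cite{EMu} construct symplectic structures on almost complex $4$--dimensional cobordisms with two overtwisted ends. Theorem~\ref{main} is a $4$--dimensional counterpart of Eliashberg's classification of overtwisted contact structures \cite{El} and of the classification of near-contact structures by Cardona and Kepplinger \cite{CK}.

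Part (2) gives the following form of the main theorem of \cite{GK}. Suppose that the double points of $\Sigma$ are positive, and let $e_i$ be the normal Euler number of $\Sigma_i$. Let $\mathfrak s$ be a $\text{spin}^\C$ structure with $c_1(\mathfrak s)\cdot\Sigma_i=\chi(\Sigma_i)+e_i$ for all $i$. Let $l_1,\dots,l_n$, $n\ge1$, be any integers with sum $d=(c_1(\mathfrak s)^2-3\sigma(X)-2\chi(X))/4$.

\begin{corollary}\label{construction}
There are a near-symplectic form $\omega$ in the class $a$, a metric for which $\omega$ is self-dual, and disjoint balls $B_1,\dots,B_n\subset X-\Sigma$ such that, if $J$ is the associated almost complex structure on $X-Z$, then:
\begin{enumerate}
\item $Z$ consists of one unknotted circle in each $B_j$.
\item $\Sigma$ is $J$--holomorphic.
\item Outside the balls $J$ induces $\mathfrak s$, and the obstruction to extending $J$ from $\p B_j$ over $B_j$ is $l_j$.
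\end{enumerate}
\end{corollary}

The conditions on $\mathfrak s$ and on $\sum l_j$ are necessary. In \cite[Theorem~1]{GK} the class $a$ is dual to an embedded surface whose complement needs no $3$--handles, $\Sigma$ is that surface with a trivial handle added, and the $l_j$ are $\pm1$ with at least one equal to $-1$.

\begin{example}
Take $X=\#^3\C P^2$, let $\Sigma$ be a line in the first summand, and let $c_1(\mathfrak s)=(3,3,1)$, so that $d=0$. Every real class which is positive on $\Sigma$ contains a form with a single zero circle for which the sphere $\Sigma$ is holomorphic. The corresponding example in \cite{GK} has two circles and a holomorphic torus.
\end{example}

Theorem~\ref{main} comes from a relative statement, in which the only quantitative hypothesis is that the volume be positive.

\begin{addendum}\label{relative}
Allow $X$ to have boundary, and let $A\supset\p X$ be a closed set with $X-A$ connected. Let $\phi_p$, $p\in D^k$, be formal forms with a common zero set $Z\not\subset A$, and let $\eta_p$ be closed $2$--forms with $\int_{X-A}\eta_p^2>0$. Suppose that $\phi_p=\eta_p$ near $A\cup Z$ for all $p$, and everywhere for $p\in\p D^k$. Then the family $\phi_p$ is homotopic, through formal forms with zero set $Z$, to a near-symplectic family $\eta_p+d\beta_p$. The homotopy is constant near $A\cup Z$ and for $p\in\p D^k$, and $\beta_p$ vanishes near $A$ and for $p\in\p D^k$.
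\end{addendum}

To pass from deformation to isotopy we need one more notion. A \emph{plug} for $\omega$ in an open set $U$ is a form $T=d\gamma$, with $\gamma$ compactly supported in $U$, such that $T=0$ near $Z$ and $\omega+sT$ is nondegenerate off $Z$ for all $s\in[0,1]$. The primitive $\gamma$ need not vanish near $Z$. Let $X$ be closed again.

\begin{addendum}\label{isotopy}
Let $\omega_0,\omega_1$ be near-symplectic forms with the same zero set $Z$, and let $U$ be any neighborhood of a point of $Z$. The following are equivalent:
\begin{enumerate}
\item $\omega_1-\omega_0=d\beta$ with $\beta=0$ near $Z$, and the two forms are joined by a path of formal forms with zero set $Z$ which is constant near $Z$.
\item There is a form $T$, a plug in $U$ for both, such that $\omega_0+T$ and $\omega_1+T$ are isotopic by an isotopy fixed near $Z$.
\end{enumerate}
\end{addendum}

As a consequence, the form can be chosen before the surface, up to a change in one small ball.

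\begin{corollary}\label{givenform}
Let $\omega$ be any near-symplectic form on $X$, let $U$ be a neighborhood of one of its zeros, and let $\Sigma$ be an embedded closed oriented surface whose components have positive $\omega$--area. Then there is a plug $T$ in $U$ such that $\Sigma$ is smoothly isotopic to a symplectic surface for $\omega+T$.
\end{corollary}

\begin{example}
Let $\omega_0,\omega_1$ be cohomologous symplectic forms, joined by a path of nondegenerate forms which is constant on a ball. Introduce the same two zero circles into both inside this ball \cite[Proposition~1.5]{Pe}, and apply Addendum~\ref{isotopy}. Thus one modification in the ball, the same for both forms, makes them isotopic.
\end{example}

\begin{remark}
We do not know whether the plug can be omitted in Addendum~\ref{isotopy}. It changes the areas of surfaces with boundary on $Z$, and Theorem~\ref{main} does not control these areas. One should not expect them to be arbitrary, because nonzero Seiberg--Witten invariants force $Z$ to bound holomorphic curves \cite{Ta2,Ge}.
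\end{remark}

The proof has three steps. A zero of $\omega$ lets us resolve double points of symplectic surfaces, including negative ones (Section~\ref{points}). This provides enough embedded symplectic surfaces to move volume into a prescribed polydisk by inflation (Section~\ref{plugs}). That in turn makes room to extend any deformation from the boundary, as long as volume remains (Section~\ref{extending}). Inflation is due to Lalonde and McDuff \cite{LM}. The use of overtwistedness next to the zero set goes back to \cite{Ho2,GK,Ta3}; see also \cite{SS,CK}.

\section{The argument modulo details}

Families are continuous in the $C^\infty$ topology and have compact parameter spaces. Neighborhoods and compact supports are understood to be independent of the parameter. Nondegenerate forms always have positive square, and the volume of $\omega$ is $\int\omega^2$. For a hypersurface $Y$, the symbol $\omega|Y$ denotes the pullback.

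\begin{proof}[Proof of Addendum~\ref{relative}]
First we confine the problem to a ball. Triangulate $X$ so finely that $\phi_p=\eta_p$ near the union $A'$ of the simplices meeting $A\cup Z$. Apply Gromov's theorem (Proposition~\ref{gromov}) to the $3$--skeleton, relative to $A'$. After a homotopy of $\phi_p$, and after adding to $\eta_p$ an exact form of the permitted kind, we have $\phi_p=\eta_p$ outside finitely many disjoint balls in $X-A-Z$. The numbers $v_p=\int_{X-A}\eta_p^2$ have not changed. As $X-A-Z$ is connected, the balls lie in the interior of a single ball $B\subset X-A-Z$. Let $B'$ be a slightly larger ball, and put $M=X-A-\Int B$ and $Y=\p M$. Then $M$ is connected, and $\eta_p$ is near-symplectic on $M$ with nonempty zero set.

Next we solve the problem on $B'$, ignoring $M$. Replacing the coefficients $\phi(x)$ of a form by $\phi(rx)$, $r\in[0,1]$, retracts both the nondegenerate and the symplectic forms on $B'$ onto the constant ones. Hence there are nondegenerate forms $\phi_{p,s}$ on $B'$, $s\in[0,1]$, which are symplectic for $s=1$ and equal to $\phi_p$ when $(p,s)$ lies in
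\[ Q_0=(D^k\times0)\cup(\p D^k\times[0,1]). \]
For $(p,s)$ in the boundary of $D^k\times[0,1]$ they are closed near $Y$. Extend these closed forms near $Y$ to all parameters by convexity, and apply Proposition~\ref{gromov} along $Y$. We may then assume that every $\phi_{p,s}$ is closed near $Y$.

Now we arrange that $M$ does not run out of volume. Let $\sigma_{p,s}=\phi_{p,s}|Y$. Since $Y$ is a sphere, $\sigma_{p,s}=d\lambda_{p,s}$, with $\lambda_{p,s}$ depending linearly on $\sigma_{p,s}$. Put $\ell(p,s)=\int_Y\lambda_{p,s}\w\sigma_{p,s}$. On $Q_0$, Stokes' theorem for $\eta_p$ on $B$ gives $v_p+\ell(p,s)=\int_M\eta_p^2>0$. Multiplying $\phi_{p,s}$ by a constant $r$ multiplies $\ell$ by $r^2$, and $v_p>0$. So, using a continuous factor $r(p,s)\in(0,1]$ which is $1$ on $Q_0$ and small outside a neighborhood of $Q_0$, we may assume that $v_p+\ell(p,s)>0$ everywhere. With $\alpha_{p,s}=\lambda_{p,s}-\lambda_{p,0}$ this reads
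\[ \int_M\eta_p^2+\int_Y\alpha_{p,s}\w(2\sigma_{p,0}+d\alpha_{p,s})>0. \]

This is the hypothesis of Proposition~\ref{extension}, the main technical result of the paper. It provides near-symplectic forms $\omega_{p,s}=\eta_p+d\mu_{p,s}$ on $M$, with the same zero set as $\eta_p$ and equal to $\eta_p$ near it, such that $\omega_{p,s}|Y=\sigma_{p,s}$. The $\mu_{p,s}$ have compact support in $M$ and vanish for $(p,s)\in Q_0$.

It remains to glue. At a point of $Y$, with $y$ a normal coordinate, the forms with pullback $\sigma$ are $\sigma+dy\w\theta$, and their square $2\,dy\w\theta\w\sigma$ is linear in $\theta$. So the segment from $\omega_{p,s}$ to $\phi_{p,s}$ consists of symplectic forms near $Y$. Integration along a collar gives a primitive of their difference which vanishes at the points of $Y$. Moser's argument then gives diffeomorphisms of $M$, supported in the collar and trivial on $Q_0$, after which $\omega_{p,s}=\phi_{p,s}$ near $Y$. The forms $\phi_{p,s}$ on $B$, $\omega_{p,s}$ on $M$ and $\phi_p$ on $A$ now fit together to give the homotopy, and they are closed when $s=1$.

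On $M$ the final form differs from $\eta_p$ by the differential of a compactly supported $1$--form. Extend this $1$--form over $B$. What is left is a closed $2$--form supported in $B$, which has a primitive supported in $B'$. Both choices can be made linearly, and they give $\beta_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We must deform a map $p\mapsto\phi_p$ from $(D^k,\p D^k)$ to $(\mathcal F(\Sigma),\mathcal N(a,\Sigma))$ into $\mathcal N(a,\Sigma)$, relative to $\p D^k$. For any fixed metric, the self-dual part of $\phi_p$ vanishes transversely, and exactly on the zero set $Z_p$ of $\phi_p$. So $Z_p$ moves by an isotopy in $X-\Sigma$. Pulling back by a family of diffeomorphisms, isotopic to the identity and fixed near $\Sigma$, we may assume that $Z_p=Z$ is constant. We undo this at the end.

By convexity there are closed forms $\eta_p$ in the class $a$ with $\eta_p=\phi_p$ on $\p D^k$. By Lemma~\ref{closing} we may assume that $\phi_p=\eta_p$ near $\Sigma\cup Z$. Now $X-\Sigma$ is connected and $\int_{X-\Sigma}\eta_p^2=a^2>0$, so Addendum~\ref{relative} with $A=\Sigma$ gives the deformation. The zero set of each $\phi_p$ stays fixed during it, so the cases $k=1$ and $k=0$ give (1) and (2).
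\end{proof}

\begin{proof}[Proof of Addendum~\ref{isotopy}]
If (2) holds, then the isotopy and the two segments $\omega_i+sT$ form the required path, and Cartan's formula gives $\beta$.

Assume (1), and let $I\subset Z$ be an open arc through the given point. For later use we weaken the assumption on $\beta$, asking only that it vanish near $Z-I$ and be closed near $Z$. Apply Addendum~\ref{relative} with $k=1$, $A=Z-I$ and $\eta_t=\omega_0+t\,d\beta$. We get a near-symplectic path $\omega_t=\omega_0+d\beta_t$, constant near $Z$, where $\beta_0=0$, $\beta_1=\beta$ and $\beta_t=0$ near $Z-I$. Put $f(t)=\int_I\beta_t$.

Shrink $U$ so that $U\cap Z\subset I$ and the path is constant on $U$. By Lemma~\ref{period} there is a plug $T'=d\gamma$ in $U$ for which $C=\int_I\gamma$ satisfies $|C|>2\max|f|$. Then
\[ \omega_t'=\omega_t+\big(\tfrac12-f(t)/C\big)T' \]
is near-symplectic, and $\omega'_t-\omega'_0=d(\beta_t-f(t)\gamma/C)$. This primitive is closed near $Z$ and has integral zero over each circle. After subtracting an exact form it vanishes near $Z$. Moser's argument on $X-Z$, applied to a piecewise linear approximation of the path, gives an isotopy from $\omega_0'$ to $\omega_1'$ fixed near $Z$. If $\beta=0$ near $Z$ then $f(1)=0$, and we take $T=T'/2$.
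\end{proof}

The two corollaries are proved in Section~\ref{spinc}.

\section{Symplectic and contact background}

\begin{proposition}[Gromov]\label{gromov}
Let $W$ be a compact 4--manifold, $K\subset W$ a polyhedron of dimension at most $3$, and $A'\subset W$ a closed set containing $K\cap\p W$. For $p\in D^k$ let $\eta_p$ be a closed $2$--form and $\phi_p$ a $2$--form which is nondegenerate off $A'$. Suppose that they agree near $A'$ and for $p\in\p D^k$. Then $\phi_p$ is homotopic, through families with the same properties, to a family equal to $\eta_p+d\beta_p$ near $K$, where $\beta_p$ vanishes near $A'$ and for $p\in\p D^k$.
\end{proposition}

This is a standard case of relative parametric holonomic approximation \cite[Theorem~3.1.2 and Section~10.2]{EMi}. By openness we may assume that $\phi_p=\eta_p$ for $p$ near $\p D^k$. Approximate the $1$--jet of a $1$--form with value $0$ and derivative $\phi_p-\eta_p$. This gives $\beta_p$ with $\eta_p+d\beta_p$ uniformly close to $\phi_p$ near an isotoped copy of $K$. Then interpolate linearly, and pull back by the isotopy.

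Contact structures are positive and co-oriented.

\begin{proposition}[Eliashberg \cite{El}; see also \cite{BEM}]\label{eliashberg}
Let $A$ be a closed subset of an oriented $3$--manifold $Y$, with $Y-A$ relatively compact.
\begin{enumerate}
\item A plane field which is contact near $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure.
\item If two contact structures are homotopic as plane fields relative to a neighborhood of $A$, and both are overtwisted on every component of $Y-A$, then they are isotopic by an isotopy fixed near $A$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Traynor \cite{Tr}; see {\cite[Theorem~1]{Gu}}]\label{folding}
There is a constant $c_0>0$ such that the product of a closed disk of area $x$ and a closed rectangle of area $y$ embeds symplectically in the cube $(0,\delta)^4$ whenever $y\le c_0\delta^2$ and $xy\le c_0\delta^4$.
\end{proposition}

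On $\R^4$ with coordinates $(t,x_1,x_2,x_3)$ put $\theta_1=dt\w dx_1+dx_2\w dx_3$, and define $\theta_2,\theta_3$ by cyclic permutation. The form
\[ \Theta=x_1\theta_1+x_2\theta_2-2x_3\theta_3 \]
is near-symplectic and vanishes on the $t$--axis.

\begin{proposition}[Honda \cite{Ho2}; see {\cite[Section~3]{Pe}}]\label{honda}
Each zero of a near-symplectic form has a neighborhood homeomorphic to a neighborhood of $0$ in $(\R^4,\Theta)$, by a map which takes $Z$ to the axis and is a smooth symplectomorphism off $Z$.
\end{proposition}

The argument is local. In suitable coordinates $\omega=\sum S_{ij}(t)x_i\theta_j+O(|x|^2)$, where $S(0)$ is diagonal with signs $(+,+,-)$. Along the segment from $\omega$ to $\Theta$ the inverse of the form is $O(|x|^{-1})$, while $\omega-\Theta$ has a primitive which is $O(|x|^2)$. So Moser's vector field is $O(|x|)$ and can be integrated.

If $E$ is the Euler vector field of $\R^4$, then $E/3$ is a Liouville field for $\Theta$. Thus $\lambda=\imath_E\Theta/3$ is a contact form on the unit sphere minus its two poles. On the $2$--sphere cut out by $t=t_0$, which links the axis,
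\begin{equation}\label{disk}
\lambda=-x_3(t_0\,dx_3+x_1dx_2-x_2dx_1).
\end{equation}
This vanishes along $x_3=0$, so each hemisphere is an overtwisted disk. The Euler class of $\ker\lambda$ on this $2$--sphere equals $c_1(\Theta)$ on it. Up to sign that is twice the degree of $\Theta/|\Theta|$, so it is $\pm2$.

Finally we need a familiar fact about circles.

\begin{lemma}\label{circles}
Let $\gamma_s$ be a homotopy between two embedded circles in a symplectic 4--manifold, sweeping out total area zero. Then there is a compactly supported Hamiltonian isotopy $\psi_s$ with $\psi_1\circ\gamma_0=\gamma_1$, such that $\psi_s\circ\gamma_0$ is homotopic to $\gamma_s$ relative to $s=0,1$.
\end{lemma}

\begin{proof}
By general position we may take $\gamma_s$ to be an isotopy, stationary near $s=0,1$. Let $\kappa(s)$ be the area swept out up to time $s$. Choose a family of small Darboux charts $(x_1,y_1,x_2,y_2)$ meeting $\gamma_s$ exactly in the $x_1$--axis. Choose compactly supported, $C^0$--small functions $f,g$ of $x_1$ with $\int f\,dg=1$, and a cutoff $\rho(s)$ which is $0$ at $s=0,1$ and $1$ on the support of $\kappa$. Replace the axis by the graph $(x_2,y_2)=(\rho(s)f,\pm\kappa(s)g)$. For the right sign, the area swept out is now zero at all times. The covector field $\omega(\dot\gamma_s,\cdot)$ along $\gamma_s$ then has integral zero, so it extends to the differential of a compactly supported function $H_s$. These functions generate $\psi_s$.
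\end{proof}

\section{Resolving double points}\label{points}

Transverse links are oriented so that the contact form is positive on them. For a Seifert surface $S$ of such a link $L$, let $e(\xi,S)$ be the Euler number of $\xi$ over $S$ relative to the line field $\xi\cap TS$ along $L$. The next lemma is close to the construction of Legendrian ribbons by Baader, Cieliebak and Vogel \cite{BCV}. The added point is that a sphere with Euler number $2$ removes the numerical obstruction.

\begin{lemma}\label{ribbon}
Let $\xi$ be a contact structure on $Y=S^2\times\R$ which has Euler number $\pm2$ on $S^2$ and has overtwisted disks outside every compact set. Let $L$ be a nonempty transverse link with a connected Seifert surface $S_0$. Then $0\times L$ bounds a compact, connected, embedded symplectic surface in the symplectization $(-\infty,0]\times Y$, cylindrical near its boundary. This surface is homologous to $S_0$ plus $\frac12|e(\xi,S_0)-\chi(S_0)|$ copies of $S^2$, all with the same orientation.
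\end{lemma}

\begin{proof}
Let $S$ be any connected Seifert surface, extended slightly past $L$. Let $r$ be a collar coordinate on $S$, increasing outwards. After multiplying a contact form $\alpha$ by a function equal to $e^{Cr}$ near $L$, with $C$ large, we have $d\alpha|S>0$ near $L$. The Reeb flow then gives coordinates near $L$ in which $\alpha=dz+\beta$, with $\beta=\alpha|S$. Since $\int_L\beta>0$ and $S$ is connected, $\beta$ extends from a neighborhood of $L$ to a form on $S$ with $d\beta>0$. Extend the coordinates to a neighborhood $S\times(-\epsilon,\epsilon)$ and put $\xi'=\ker(dz+\beta)$. This contact structure agrees with $\xi$ near $L$.

Projection along $\p_z$ identifies $\xi'$ with $TS$, so $e(\xi',S)=\chi(S)$. In a trivialization of $TY$, the two plane fields give maps $S\to S^2$ which agree near $L$, and their difference degree is $\pm\frac12(e(\xi,S)-\chi(S))$. In particular this is an integer. If it is zero, the plane fields are homotopic near $S$ relative to a neighborhood of $L$.

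Tube $S$ to a sphere $S^2\times\{t\}$ disjoint from it. Because $S$ has boundary, the tube can reach $S$ from either side, so the sphere can be added with either orientation. This changes $e(\xi,S)$ by $\pm2$, with the sign at our disposal, and does not change $\chi(S)$. Starting from $S_0$ and repeating, we reach a surface $S$ with $e(\xi,S)=\chi(S)$.

Choose an overtwisted disk disjoint from $S$, and a compact set $Y_0=S^2\times[-C,C]$ containing both in its interior. We can now extend $\xi'$ to a plane field which equals $\xi$ outside a neighborhood of $S$, and is homotopic to $\xi$ by a homotopy supported there and constant near $L$. By Proposition~\ref{eliashberg}(1) we make it contact, without changing it near $S$, near the disk, or near $Y-\Int Y_0$. By Proposition~\ref{eliashberg}(2) it is isotopic to $\xi$, by an isotopy fixed near $L\cup(Y-\Int Y_0)$. After moving $S$ by this isotopy, we have a contact form $\alpha'$ for $\xi$ with $d\alpha'|S>0$.

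Write the symplectization as $(\R\times Y,d(e^u\alpha'))$ and consider $(0\times S)\cup([0,\infty)\times L)$. Round the corner using a regular curve $(u(\tau),r(\tau))$ with $u',r'\ge0$. If $\vartheta$ is the coordinate along $L$, the symplectic form pulls back to
\[ e^u\big(u'\,\alpha'(\p_\vartheta)+r'\,d\alpha'(\p_r,\p_\vartheta)\big)\,d\tau\w d\vartheta>0. \]
So we have an embedded symplectic surface which is a cylinder over $L$ outside a compact set. Translate it far enough in the negative direction, and cut it off at the original level $0$.
\end{proof}

\begin{proposition}\label{resolve}
Let $(V,\omega)$ be a connected near-symplectic 4--manifold, possibly open, with $Z\neq\emptyset$. Let $F$ be a symplectic surface disjoint from $Z$, properly immersed in $V$ with transverse double points, and let $x$ be an interior point of $F$. Then the one or two small disks of $F$ through $x$ can be replaced by a connected embedded surface in $V-Z$, disjoint from the rest of $F$, so that the result is smooth and symplectic.

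The new piece and the old differ in $H_2(V-Z)$ by $g$ times a linking sphere of $Z$, so they are homologous in $V$. We may take $|g|$ as large as we like.
\end{proposition}

\begin{proof}
After a $C^1$--small perturbation, the sheets through $x$ are linear in a Darboux chart. They form the cone on a transverse link $L$ in the standard $S^3$.

Join the standard symplectic ball to the ball $(B^4,\Theta)$ by a Weinstein $1$--handle \cite{We}, attached away from $L$ and from the axis. The result $W$ has an outward pointing Liouville field which is radial on the two balls. Its backward flow carries $W$ into any given neighborhood of an arc $\Gamma$, made of two radii and the core of the handle. The boundary of $W$ minus the two poles is a contact manifold $Y\cong S^2\times\R$. By \eqref{disk} and the remarks after it, $Y$ satisfies the hypotheses of Lemma~\ref{ribbon}.

Map a neighborhood of one end of $\Gamma$ into $V$ by the Darboux chart at $x$, and a neighborhood of the other end by Proposition~\ref{honda}. Since $V-F-Z$ is connected, these maps extend to an embedding of $\Gamma$ whose interior misses $F\cup Z$. The stabilizer of a nonzero vector in $Sp(4,\R)$ is connected, so the differential extends along $\Gamma$ to a symplectic bundle isomorphism. By Moser's argument we get an embedding of a neighborhood of $\Gamma$, symplectic off the axis. If the neighborhood is small, it meets $F$ only in the cone on $L$.

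Flow $W$ backwards into this neighborhood. Its image contains the negative half of the symplectization of $Y$, and meets $F$ exactly in $x$ and the half cylinder over $L$. Replace these by the surface of Lemma~\ref{ribbon}, taking $S_0$ in the standard $S^3$. The cone and $S_0$ are homologous inside the standard ball, which gives the statement about homology. Adding trivial handles to $S_0$ makes $|g|$ large.
\end{proof}

\section{Constructing plugs}\label{plugs}

Let $\Delta$ be a closed round disk about $0\in\R^2$, with area form $\omega_\Delta$, and put $\Delta_i=\frac i6\Delta$. Let $R$ be an open rectangle with area form $\omega_R$, and let $R'\subsetneq R$ be a relatively closed subrectangle. A \emph{box} in $(V,\omega)$ is an open set $P\subset V$, identified symplectically with $\Int\Delta\times R$, such that $K_0=\Delta_2\times R'$ is closed in $V$.

\begin{proposition}\label{inflation}
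There is a universal constant $c>0$ with the following property. Let $P$ be a box in a connected near-symplectic 4--manifold $(V,\omega)$ without boundary, with $Z\ne\emptyset$. Let $\tau\ge0$ be a $2$--form with compact support in $\Int R'$, and suppose that
\[ \area(\Delta)\int_R\tau<c\int_{V-\overline P}\omega^2 . \]
Then there is a plug $T$ in $V$ with $T=\tau$ on $\Delta_1\times R'$.
\end{proposition}

What matters is that the area of $R$ does not appear. The box may be arbitrarily thin.

\begin{proof}
Let $c=c_0/24$, and assume $\tau\neq0$. Choose $v<\int_{V-\overline P}\omega^2$ with $\area(\Delta)\int\tau\le cv$.

\emph{The reservoirs.} Fill most of $V-\overline P-Z$ with disjoint Darboux charts and cut these by a grid. For all small $\delta$ this gives $N$ disjoint symplectic cubes of side $\delta$, with $N\delta^4\ge v/4$. Put $b=\frac1N\int\tau$. Then $6b\area(\Delta)\le c_0\delta^4$, and hence also $6b\le c_0\delta^2$ if $\delta$ is small. By Proposition~\ref{folding}, the $i$th cube contains a copy $P_i$ of $\Delta\times(R^-\cup R^+)$, where $R^\pm$ are closed squares of area $3b$ with a common edge. Let $w^\pm$ be their centers. In $P_i$ put
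\[ K_i=(\Delta\times R^-)\cup\big((\Delta-\Int\Delta_4)\times R^+\big), \]
and let $K=K_0\cup K_1\cup\dots\cup K_N$. The $K_i$ have disjoint open neighborhoods in which their complements are connected, so $V-K$ is connected. The interior of each $K_i$ is contractible.

\emph{The surface.} Choose distinct points $w_1,\dots,w_N\in\Int R'$. The circles $\p\Delta_3\times w^+\subset P_i$ and $\p\Delta_3\times w_i\subset P$ lie in $V-K-Z$, and there is a homotopy between them in this set, as follows. Shrink the first across $\Delta_3\times w^+$ to a point. Move the point to $0\times w$, where $w\in R-R'$. Expand it across $\Delta_3\times w$, and then move $w$ to $w_i$. This homotopy sweeps out area zero, and together with the disks $\Delta_3\times w^+$ and $\Delta_3\times w_i$ it forms a null-homotopic sphere in $V$.

Let $\psi^i$ be the symplectomorphism, compactly supported in $V-K-Z$, given by Lemma~\ref{circles}. Put
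\[ F_i=(\Delta_3\times w_i)\cup\psi^i\big((\Delta_5-\Int\Delta_3)\times w^+\big), \]
where the first piece lies in $P$ and the annulus is taken from $P_i$. This is a piecewise smooth disk $f(r,\vartheta)$ with $\omega(\p_rf,\p_\vartheta f)>0$ on both sides of the crease. The inequality is convex in $\p_rf$, and $\p_\vartheta f$ is continuous, so it survives mollification in $r$ near the crease. Thus we may take $F_i$ to be an immersed symplectic disk. It is homologous in $V$, relative to its boundary, to $\Delta_5\times w^+\subset P_i$. It meets $K$ only in the flat pieces $\Delta_2\times w_i$ and $(\Delta_5-\Int\Delta_4)\times w^+$.

Perturb $\bigcup F_i$ away from $K$ so that it has only transverse double points. Resolve these one at a time by Proposition~\ref{resolve}, applied in $V-K$. We obtain a compact embedded symplectic surface $F\subset V-Z$, unchanged near $K$.

Close up each boundary circle of $F$ inside $K_i$, using the annulus $\p\Delta_5\times[w^+,w^-]$ and the disk $\Delta_5\times w^-$ with reversed orientation. Call the result $\overline F$. Each component $\overline G$ of $\overline F$ is homologous in $V$ to a sum of closed up disks $F_i$, and so it is null-homologous. Frame $\overline G\cap K$ by translating the second coordinate, in a direction transverse to $[w^+,w^-]$ in the reservoirs. The obstruction to extending this framing over the connected surface $\overline G-K$ is $\overline G\cdot\overline G=0$. Hence $F$ has a tubular neighborhood $F\times D^2_\epsilon$ which near $K$ is given by translating the second coordinate. For small $\epsilon$ it misses $Z$, it meets $K$ only along the flat pieces, and all the surfaces $F\times\{u\}$ are symplectic.

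\emph{The form.} Let $\tau_\epsilon\ge0$ be a compactly supported $2$--form on $\Int D^2_\epsilon$ with integral $b$, and write $\tau_w$ for its translate centered at $w$. Choose $\tau^-$ supported in $\Int R^-$, with integral $b$ and $0\le\tau^-\le\frac12\omega_{R^-}$. There are $1$--forms $\nu_0$ and $\nu_1$, compactly supported in $\Int R'$ and $\Int(R^-\cup R^+)$, with
\[ d\nu_0=\sum_i\tau_{w_i}-\tau,\qquad d\nu_1=\tau_{w^+}-\tau^-. \]
Let $\rho_0,\rho_1\colon\Delta\to[0,1]$ be radial functions, with $\rho_0=0$ on $\Delta_1$ and $\rho_0=1$ near $\p\Delta_2$, and with $\rho_1=1$ on $\Delta_5$ and $\rho_1=0$ near $\p\Delta$. Define
\[ T=\begin{cases}
\tau+d(\rho_0\nu_0)&\text{on }K_0,\\
d(\rho_1\nu_1)&\text{on }K_i,\ i\ge1,\\
\text{the pullback of }\tau_\epsilon&\text{on }(F\times D^2_\epsilon)-K,\\
0&\text{elsewhere.}
\end{cases} \]
These formulas agree near the frontier of $K$. So $T$ is smooth and closed, has compact support in $V-Z$, and equals $\tau$ on $\Delta_1\times R'$.

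We have $T^2=0$ everywhere; on $K$ this is because $T$ does not involve the angular differential of $\Delta$. Off $K$ we have $\omega\w T\ge0$, because the surfaces $F\times\{u\}$ are symplectic. On $K$ the terms $d\rho_j\w\nu_j$ have zero product with $\omega$, so
\begin{align*}
\omega\w T&=\omega_\Delta\w\Big((1-\rho_0)\tau+\rho_0\sum_i\tau_{w_i}\Big)\ge0&&\text{on }K_0,\\
\omega\w T&=\rho_1\,\omega_\Delta\w(\tau_{w^+}-\tau^-)\ge-\tfrac14\omega^2&&\text{on }K_i,\ i\geq 1.
\end{align*}
Therefore $(\omega+sT)^2\ge\frac12\omega^2$ for $s\in[0,1]$.

Finally, $T$ differs from $b$ times a Thom form of $\overline F$ (with its corners rounded) by a closed form compactly supported in $\Int K$, and $H^2_c(\Int K)=0$. So $T$ is Poincar\'e dual to $b[\overline F]$ in $V-Z$, and in $V$. As $[\overline F]=0$ in $H_2(V)$, the form $T$ has a primitive with compact support in $V$.
\end{proof}

\begin{lemma}\label{period}
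In any neighborhood $U$ of a zero of a near-symplectic form there are plugs $d\gamma$ with $|\int_Z\gamma|$ arbitrarily large.
\end{lemma}

\begin{proof}
We may assume that $(U,Z\cap U)$ is diffeomorphic to $(\R^4,\R)$. Choose one small reservoir $P_1\subset U-Z$, which fixes $b>0$, and use no box. Apply Proposition~\ref{resolve} in $U-K_1$ at the center of the flat disk $\Delta_5\times w^+$, with $|g|$ large. Call the new surface $F$. Then $\overline F$ is null-homologous in $U$, and is $g$ times the linking sphere in $U-Z$. The construction above gives a plug $T=d\gamma$ dual to $b[\overline F]$ in $U-Z$. Integrating $T$ over a half plane bounded by $Z\cap U$ gives $\int_Z\gamma=\pm bg$.
\end{proof}

\section{Extending deformations from the boundary}\label{extending}

In this section $M$ is a connected oriented 4--manifold, possibly noncompact, with compact boundary $Y$. All near-symplectic forms on $M$ have the same zero set $Z$, which is nonempty and disjoint from $Y$. A compactly supported $1$--form $\mu$ on $M$ is \emph{admissible} for $\omega$ if $d\mu=0$ near $Z$ and $\omega+d\mu$ is nondegenerate off $Z$. Its support may meet $Y$. If $\sigma=\omega|Y$ and $\alpha=\mu|Y$, then by Stokes' theorem the volume of $\omega+d\mu$ is
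\begin{equation}\label{volume}
\int_M\omega^2+\int_Y\alpha\w(2\sigma+d\alpha).
\end{equation}

A \emph{flow box} for a nowhere zero closed $2$--form $\sigma$ on $Y$ is an embedding of $\Delta\times[0,1]$ in $Y$, with coordinates $(z,t)$, in which $\sigma=\omega_\Delta$ and $dt\w\sigma>0$. Its \emph{core} is $\Delta_1\times[0.4,0.6]$. We first treat a deformation supported in one core.

\begin{lemma}\label{step}
Let $q$ range over an $m$--dimensional cube. Let $\omega_q$ be near-symplectic forms on $M$ of volume greater than $v$. Suppose we are given a family of flow boxes for $\omega_q|Y$, with a fixed disk $\Delta$, and functions $h_q$ supported in their cores, such that
\[ \area(\Delta)\,\max_q\|h_q\|_{C^0}<\frac{cv}{2m+2}. \]
Then there is a family of admissible forms $\mu_q$ with $\mu_q|Y=h_q\,dt$, such that $\mu_q=0$ whenever $h_q=0$.
\end{lemma}

\begin{proof}
Extend $t$ to a function on $M$ near the flow box. Its Hamiltonian field is transverse to $Y$, and the flow gives a collar $C=\Delta\times[0,1]\times[-\epsilon,0]$, with last coordinate $y$, in which $\omega_q=\omega_\Delta+dy\w dt$. By isotopy extension, after pulling back by a family of compactly supported diffeomorphisms of $M$ fixed near $Z$, we may assume that the collar does not depend on $q$. We regard $h_q$ as a function on $C$ independent of $y$.

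We divide the volume into $m+1$ shares. By compactness of the parameter space, there are finitely many disjoint closed coordinate cubes in $\Int M-Z$ of total volume greater than $v$ for all $q$. Decrease $\epsilon$ so that $C$ misses them. Cut the cubes into thin slabs, assign the slabs cyclically to the indices $j=0,\dots,m$, and shrink them slightly to make them disjoint. The densities $\omega_q^2$ are equicontinuous, so if the slabs are thin enough, each share has volume greater than $v/(2m+2)$ for every $q$.

Choose open intervals $I_0,\dots,I_m$ with disjoint closures in $(-\epsilon,0)$. Put $R_j=(0,1)\times I_j$ and $R_j'=[0.2,0.8]\times I_j$, with area form $dy\w dt$. Join the slabs of the $j$th share, a point $z_j\in Z$, and $\p\Delta\times R_j$ by arcs running outside $C$. By general position the resulting sets can be made disjoint for different $j$. Let $V_j$ be the union of $\Int\Delta\times R_j$ with a thin open neighborhood of these slabs and arcs. The sets $V_j\subset\Int M$ are then disjoint and connected, each meets $Z$, and
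\begin{equation}\label{meets}
V_j\cap\big(\Delta_2\times[0.2,0.8]\times[-\epsilon,0]\big)=\Delta_2\times R'_j .
\end{equation}
In particular $\Int\Delta\times R_j$ is a box in $V_j$.

Let $\chi_j(y)$ increase from $0$ to $1$, with $\chi_j'$ compactly supported in $I_j$. Let $\rho(t)\in[0,1]$ be supported in $(0.2,0.8)$ and equal to $1$ on $[0.4,0.6]$. Put $\tau_j=\rho\chi_j'\,dy\w dt$, so that $\int\tau_j\le1$. Let $H=\max_q\|h_q\|_{C^0}$, which we may assume is positive. For each $q$ and $j$, Proposition~\ref{inflation} gives a plug for $\omega_q$ in $V_j$ which equals $H\tau_j$ on $\Delta_1\times R_j'$. A plug has compact support off $Z$, so it remains a plug for all nearby parameters.

Triangulate the parameter cube finely, and cover it by the open stars $O$ of the vertices of the barycentric subdivision. Let $j(O)$ be the dimension of the simplex whose barycenter is the center of $O$. Distinct stars with the same index are disjoint. For each $O$ there is a single plug $d\gamma_O$ in $V_{j(O)}$, as above, which serves for all $q\in O$. With a partition of unity $\psi_O$ subordinate to the cover, set
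\[ \mu_q=\sum_O\psi_O(q)\Big(\chi_{j(O)}(y)\,h_q\,dt+\frac{\|h_q\|_{C^0}}{H}\,\gamma_O\Big). \]
This restricts to $h_q\,dt$ on $Y$, vanishes if $h_q=0$, and is closed near $Z$.

It remains to check nondegeneracy. Outside $C_1=\Delta_1\times[0.2,0.8]\times[-\epsilon,0]$ only the plugs contribute. At most one does so at each point, and its coefficient lies in $[0,1]$, so there is nothing to prove. On $C_1$ we have $d\gamma_O=H\tau_{j(O)}$ by \eqref{meets}. The terms $\chi_j\,d_zh_q\w dt$ do not contribute to the square, and so
\[ (\omega_q+d\mu_q)^2=\Big(1+\sum_O\psi_O(q)\,\chi'_{j(O)}\big(h_q+\rho\|h_q\|_{C^0}\big)\Big)\,\omega_q^2\ \ge\ \omega_q^2 . \qedhere \]
\end{proof}

The permitted size of $h_q$ depends only on data on $Y$ and on the volume. It does not depend on how complicated the forms have become inside $M$. This is what allows the lemma to be iterated.

\begin{proposition}\label{extension}
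Let $\omega_p$, $p\in D^k$, be near-symplectic forms on $M$ whose volumes are finite and continuous in $p$. Let $\alpha_{p,s}$, $s\in[0,1]$, be $1$--forms on $Y$ with $\alpha_{p,0}=0$. Suppose that $\sigma_{p,s}=\omega_p|Y+d\alpha_{p,s}$ is nowhere zero, and that \eqref{volume} is positive for $\omega=\omega_p$ and $\alpha=\alpha_{p,s}$. Then there is a family $\mu_{p,s}$, admissible for $\omega_p$, with $\mu_{p,s}|Y=\alpha_{p,s}$. It vanishes for $s=0$, and for every $p$ such that $\alpha_{p,s}=0$ for all $s$.
\end{proposition}

\begin{proof}
Regard $Q=D^k\times[0,1]$ as a cube of dimension $m=k+1$, and let $2v>0$ be a lower bound for \eqref{volume} on $Q$.

Given $(y_0,q_0)\in Y\times Q$, choose local coordinates $t_1,t_2,t_3$ centered at $y_0$ with $dt_i\w\sigma_{q_0}>0$ for all $i$. Let $t$ be one of them, and let $\sigma$ be a closed form $C^1$--close to $\sigma_{q_0}$. On $\{t=0\}$ write $\sigma=f\,du\w dw$ with $f>0$, and use the Darboux coordinates $(\int_0^uf,\,w)$. Then flow along the vector field in $\ker\sigma$ with $dt=1$. After an affine change of $t$, this gives a flow box for $\sigma$ centered at $y_0$. It depends continuously on $\sigma$. The disk $\Delta$ and the affine change can be taken independent of $\sigma$, and all the cores contain a fixed neighborhood $N$ of $y_0$.

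Cover $Y\times Q$ by the interiors of finitely many sets $N\times Q'$, where $Q'\subset Q$ is a small cubical neighborhood of $q_0$. There is $\delta>0$ such that the three corresponding flow boxes are defined for every closed $\sigma$ within $C^1$--distance $\delta$ of some $\sigma_q$, $q\in Q'$. A partition of unity writes any family of $1$--forms $\zeta_q$ on $Y$ as
\[ \zeta_q=\sum_{l=1}^Lh_{l,q}\,dt_l,\qquad \|h_{l,q}\|_{C^2}\le C\|\zeta_q\|_{C^2}. \]
Here $h_l$ is supported in the interior of one of the sets $N\times Q'$, $t_l$ is one of the three coordinates chosen for that set, and $L$ and $C$ are fixed.

Suppose that $\mu_{p,s}$ has been constructed for $s\le s_0$. For $q=(p,s)\in D^k\times[s_0,s_1]$, decompose $\zeta_q=\alpha_{p,s}-\alpha_{p,s_0}$ in this way. If $s_1-s_0$ is small enough, then:
\begin{enumerate}
\item for every partial sum $\zeta'_q$, the form $\sigma_{p,s_0}+d\zeta'_q$ is within $\delta$ of $\sigma_q$;
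\item the value of \eqref{volume} for $\omega_p$ and $\alpha_{p,s_0}+\zeta_q'$ exceeds $v$;
\item each $h_{l,q}$ satisfies the bound in Lemma~\ref{step}.
\end{enumerate}
How small $s_1-s_0$ must be depends only on the given data, and not on $s_0$ or $\mu_{p,s_0}$.

Start with the family $\omega_p+d\mu_{p,s_0}$, parametrized by $q$, and apply Lemma~\ref{step} for $l=1,\dots,L$ in turn. At the $l$th stage we work over the part of the relevant cube $Q'$ with $s_0\le s\le s_1$. The correction vanishes wherever $h_{l,q}=0$, so it extends by zero to the other parameters. Conditions (1)--(3) are the hypotheses of the lemma at each stage. Adding the corrections to $\mu_{p,s_0}$ defines $\mu_{p,s}$ for $s\le s_1$, with no change where $\zeta_q=0$. After finitely many such steps we reach $s=1$.
\end{proof}

\section{Formal forms and $\text{spin}^\C$ structures}\label{spinc}

We return to the closed manifold $X$.

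\begin{lemma}\label{formal}
Every near-positive form is homotopic to a formal one, through near-positive forms with the same zero set, by a homotopy supported near $Z$.
\end{lemma}

\begin{proof}
Choose a metric for which $\phi$ is self-dual. In normal coordinates along a zero circle, $\phi=\sum S_{ij}(t)x_i\theta_j+O(|x|^2)$, where $S$ is a loop of invertible matrices. The form $d\phi$ vanishes on the circle exactly when $S$ is symmetric and trace free. Each component of $GL(3,\R)$ has two free homotopy classes of loops. They are represented by $\pm(I-3uu^T)$, where the unit vector $u$ is either constant or turns through $\pi$. Indeed $3uu^T-I$ deforms to the rotation through $\pi$ about $u$, whose lift to the unit quaternions is $u$ itself. So a gauge transformation of $\Lambda^2_+$, homotopic to the identity with support near the circle, makes $S$ symmetric and trace free.
\end{proof}

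\begin{lemma}\label{closing}
Let $\phi_p\in\mathcal F(\Sigma)$, $p\in D^k$, have a common zero set $Z$. Let $\eta_p$ be closed forms in the class $a$, with $\eta_p=\phi_p$ on $\p D^k$. After a homotopy of $\phi_p$ in $\mathcal F(\Sigma)$ which preserves $Z$, and after replacing $\eta_p$ by some $\eta_p+d\beta_p$, we have $\phi_p=\eta_p$ near $\Sigma\cup Z$.

The homotopy and $\beta_p$ are trivial on $\p D^k$. They are trivial near $Z$ if $\phi_p=\eta_p$ there to begin with. If $\phi_p$ is closed near the double points, its values along $\Sigma$ change only by positive factors.
\end{lemma}

\begin{proof}
Let $N$ be a submanifold of dimension at most $2$, and let $\mathcal H$ be the radial homotopy operator of a tubular neighborhood. The form $\phi-\mathcal Hd\phi$ is closed, being the sum of $d\mathcal H\phi$ and the pullback of $\phi|N$. The correction $\mathcal Hd\phi$ vanishes at the points of $N$, and does so to second order if $d\phi$ vanishes there. Now $\phi^2$ is bounded below by a multiple of the squared distance to $Z$. So, when $N$ is $Z$, a double point or a part of $\Sigma$, subtracting this correction with a sufficiently narrow cutoff is a homotopy in $\mathcal F(\Sigma)$ which preserves $Z$.

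Do this first for $Z$ and for the double points. Next we correct the areas. Let $\kappa(p)$ be the smallest of the numbers $1$ and $a\cdot\Sigma_i/\int_{\Sigma_i}\phi_p$. Multiply $\phi_p$ by $\kappa(p)^{\rho}$, where $\rho$ is $1$ near $\Sigma$ and $0$ near $Z$. Then multiply by $1+\sum c_i(p)\rho_i$, where $\rho_i\ge0$ is a bump function at a smooth point of $\Sigma_i$ and $c_i(p)\geq0$ is chosen to make the area of $\Sigma_i$ equal to $a\cdot\Sigma_i$. Finally make $\phi_p$ closed along the rest of $\Sigma$. This last correction is zero near the double points, where $d\phi_p=0$ already.

On a regular neighborhood of $\Sigma\cup Z$, the form $\phi_p-\eta_p$ is now closed with zero periods. Take a primitive by means of a fixed linear right inverse of $d$ on each component, and cut it off to get $\beta_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{construction}]
On a regular neighborhood $N$ of $\Sigma$, choose an almost Hermitian structure $J_0$ for which $\Sigma$ is holomorphic. Since the double points are positive, we may take it to be flat near them. Extend the metric to $X$. A class in $H^2(N;\mathbb Z)$ is determined by its values on the $\Sigma_i$, so the hypothesis on $c_1(\mathfrak s)$ says that $J_0$ induces $\mathfrak s|N$. Thus $J_0$ is defined by a nowhere zero positive spinor for $\mathfrak s$ over $N$.

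A generic extension of this spinor has finitely many zeros, and these lie in one ball in $X-N$. So $J_0$ extends outside the ball, inducing $\mathfrak s$. The obstruction to extending over the ball is $d$, and it can be distributed as $l_1,\dots,l_n$ among disjoint smaller balls $B_1,\dots,B_n$ \cite[Section~5]{GK}. Outside these balls let $\phi$ be the fundamental $2$--form of $J_0$.

Trivialize $\Lambda^2_+$ over $B_j$, so that along $\p B_j$ the form $\phi$ is a map $h\colon S^3\to S^2$. Fix $e\in S^2$. By the Pontrjagin construction we may assume, after a homotopy, that $-e$ is a regular value whose preimage is an unknot. Extend $\phi$ over $B_j$ by $(1-\rho(r))e+\rho(r)h$, where $\rho$ rises from $0$ near the center to $1$ near the boundary and crosses $\frac12$ once, transversely. This section vanishes transversely along one unknotted circle. By Lemma~\ref{formal} we may take $\phi\in\mathcal F(\Sigma)$.

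Lemma~\ref{closing} and Addendum~\ref{relative}, with $A=\Sigma$, now deform $\phi$ to a form $\omega\in\mathcal N(a,\Sigma)$ without moving $Z$. Along $\Sigma$ the form $\omega$ is a positive multiple of $\phi$, so it is compatible with $J_0$. Choose a metric for which $\omega$ is self-dual. Off $Z$, the conformal classes of such metrics correspond to the $\omega$--compatible almost complex structures, which are the sections of a bundle with contractible fibers. So we can change the metric near $\Sigma$ to get $J=J_0$ along $\Sigma$. Outside the balls $J$ is homotopic to $J_0$, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{givenform}]
Move $\Sigma$ off $Z$. Tubing $\Sigma_i$ to a small linking sphere of $Z$, with either orientation, is an isotopy in $X$, and it changes $c_1(\omega)\cdot\Sigma_i$ by $\pm2$. Since $c_1$ reduces to $w_2$, we can arrange that $c_1(\omega)\cdot\Sigma_i=\chi(\Sigma_i)+e_i$ for all $i$. Over a closed oriented surface, two nondegenerate forms on $TX$ with the same $c_1$ are homotopic. So $\omega$ is homotopic, with support near $\Sigma$, to a form in $\mathcal F(\Sigma)$.

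Let $I\subset Z$ be an open arc through the given zero. Apply Lemma~\ref{closing} with $\eta=\omega$, and then Addendum~\ref{relative} with $A=\Sigma\cup(Z-I)$. We get a near-symplectic form $\omega_1=\omega+d\beta$ which is positive on $\Sigma$, with $\beta=0$ near $Z-I$. It is joined to $\omega$ by a path of formal forms with zero set $Z$ which is constant near $Z$. Shrink $U$ so that it misses $\Sigma$. The proof of Addendum~\ref{isotopy} gives a plug $T'$ in $U$ such that $\omega+\frac12T'$ is isotopic to $\omega_1+rT'$ for some $r\in[0,1]$. The latter form is positive on $\Sigma$, so we take $T=\frac12T'$.
\end{proof}

\end{document}
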